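\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\let\phi\varphi
\let\epsilon\varepsilon
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\PP}{\mathbf{P}^1}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Bt}{\widetilde{\mathbf{B}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Gal}{Gal}
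\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}

\title[Galois representations and filtered $(\varphi,N,\Theta)$-modules]{Families of Galois representations and filtered $(\varphi,N,\Theta)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a finite extension of $\Qp$. Fontaine's filtered $(\phi,N)$-modules classify the semistable representations of the absolute Galois group of $K$. We show that if the relation $N\phi=p\phi N$ is relaxed by a term which turns out to be the Sen operator, then the same linear algebra describes an open subset of the space of all $p$-adic representations, and that this subset is dense in a neighbourhood of every semistable representation. We extend the theorem of Colmez and Fontaine to these modules. The proofs use Fuchsian differential systems and the overconvergence of $(\phi,\tau)$-modules in families. As applications, we obtain explicit equations for the full deformation space at any semistable point, and new $p$-adic limits of crystalline representations.
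\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $K$ be a finite extension of $\Qp$, with maximal unramified subfield $F$ and absolute Galois group $\G_K$. A semistable representation of $\G_K$ is determined by a finite amount of linear algebra, namely Fontaine's filtered $(\phi,N)$-module. By the theorem of Colmez and Fontaine \cite{CF}, the modules which occur are the weakly admissible ones. Berger \cite{Ber} and Kisin \cite{Kis} reproved this with $p$-adic differential equations, and Fargues and Fontaine \cite{FF} with vector bundles on their curve.

Semistable representations are very special. A general representation is described by a $(\phi,\Gamma)$-module, or by one of Caruso's $(\phi,\tau)$-modules \cite{Car}. These are overconvergent \cite{CC,GP}, also in families, by the work of Berger and Colmez \cite{BC08} and of Karnataki and Poyeton \cite{KP}. However, they are given by matrices of power series subject to a commutation relation which is hard to solve. The known explicit constructions start from de Rham representations or from Colmez's trianguline representations \cite{Col}; for instance, the computations of \cite[\S 7]{KP} concern characters and their extensions. In dimension at least $2$, such families have positive codimension. Mikami \cite{Mik} has recently shown that the stack of $(\phi,\Gamma)$-modules has smooth charts, but these come from deformation theory and are not explicit.

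Our goal is to show that most representations near a semistable one are again described by linear algebra. We take coefficients in a large enough finite extension $E$ of $\Qp$. A \emph{filtered $(\phi,N,\Theta)$-module} is a filtered $\phi$-module $D$ over $K$, with a linear endomorphism $N$ of $D$ and a linear endomorphism $\Theta$ of $D_K=K\otimes_FD$ preserving the filtration, such that
\begin{equation}\label{rel}
p\phi N-N\phi=\Tr_{K/F}(\Theta)\,\phi .
\end{equation}
Fontaine's modules are those with $\Theta=0$. If $K=\Qp$, then \eqref{rel} merely defines $\Theta$, so that $(\phi,N)$ is an arbitrary pair of matrices with $\phi$ invertible.

We say that $D$ is \emph{convergent} if it satisfies a non-resonance condition and if two explicit power series converge (definition \ref{convergent}). Fontaine's modules are convergent. We say that $D$ is \emph{generic} if, for each embedding in $E$, the eigenvalues of $N$ are pairwise distinct modulo $\Zp$, and so are those of $\Theta$. Generic modules with $N$ and $\Theta$ small are convergent.

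To a convergent $D$ we attach, by an exact functor, a $\G_K$-equivariant bundle $\cE(D)$ on the Fargues--Fontaine curve. We say that $D$ is \emph{admissible} if $\cE(D)$ comes from a representation $V(D)$. When $\Theta=0$, this is Fontaine's $V_{\mathrm{st}}(D)$.

\begin{main}\label{A}
Let $D$, $D_1$ and $D_2$ be convergent filtered $(\phi,N,\Theta)$-modules.
\begin{enumerate}
\item If $D$ is admissible, the Sen weights of $V(D)$ are the eigenvalues of $\Theta-i$ on $\mathrm{gr}^iD_K$, for $i\in\Z$.
\item If $D_1$ and $D_2$ are admissible and $D_1\oplus D_2$ is convergent, then
\[
\Hom(D_1,D_2)=\Hom_{\G_K}(V(D_1),V(D_2)),\qquad \Ext^1(D_1,D_2)=\Ext^1_{\G_K}(V(D_1),V(D_2)).
\]
\item Assume that the additive group generated by the eigenvalues of $N$ and $\Theta$ contains no nonzero integer. Then the equivariant subbundles of $\cE(D)$ correspond to the subobjects of $D$, and $D$ is admissible if and only if it is weakly admissible.
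\end{enumerate}
\end{main}

In (2), the right hand side classifies \emph{all} extensions, with no de Rham condition. This is why we obtain families of full dimension. Let $\cX$ be the disjoint union of the rigid generic fibres of the framed deformation rings in dimension $d$. Its points are the continuous homomorphisms $\G_K\to\GL_d(\overline{\Z}_p)$, and we give this set the topology of uniform convergence. Let $\cZ$ be the $E$-scheme of filtered $(\phi,N,\Theta)$-structures on $(F\otimes E)^d$.

\begin{main}\label{B}
Let $D$ be convergent and admissible, of rank $d$.
\begin{enumerate}
\item The deformations of $D$ and of $V(D)$ over local Artinian $E$-algebras form equivalent groupoids. Hence the completed local rings of $\cZ$ at $D$ and of $\cX$ at $V(D)$ become isomorphic after adding formal variables. This applies to every semistable representation.
\item If $D$ is generic, then over a neighbourhood $U$ of $D$ in $\cZ^{\mathrm{an}}$ the $V(D_z)$ form an analytic family $(r_z)$, and the map $(z,h)\mapsto hr_zh^{-1}$, defined near $(D,1)\in U\times\GL_d$, is a smooth map to $\cX$. In particular, the representations $V(D)$ with $D$ generic form an open subset $\cX^{\mathrm{gen}}$ of $\cX$.
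\end{enumerate}
\end{main}

At a semistable point, our construction involves small denominators, and it does not give a chart on a whole neighbourhood. Our main result is that it nevertheless describes a dense open subset of one.

\begin{main}\label{C}
Every semistable representation, and more generally every $V(D)$, has a neighbourhood in $\cX$ in which $\cX^{\mathrm{gen}}$ is open and dense. In particular, $\cX^{\mathrm{gen}}$ meets every irreducible component of $\cX$.
\end{main}

There is no assumption on $p$, on $K$, on the dimension or on the residual representation.

As an application, we consider $p$-adic limits. A limit of crystalline representations with bounded Hodge--Tate weights is crystalline, see \cite{BC08}. With unbounded weights, one also obtains certain trianguline representations \cite{Col}, including semistable ones \cite{CGY}. The operator $N$ gives a new obstruction, and new limits.

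\begin{main}\label{D}
Let $D$ be convergent and admissible. If $V(D)$ is a limit of semistable representations, then the eigenvalues of $N$ and $\Theta$ belong to $\Zp$.

Conversely, assume that $K=\Qp$ and $d=2$, that the eigenvalues of $\Theta$ are distinct, and that those of $N$ have irrational difference. If these four eigenvalues belong to $\Zp$, then $V(D)$ is a limit of crystalline representations.
\end{main}

We do not prove a converse in higher dimension.

Here is the idea of the construction. Let $\pi$ be a uniformizer of $K$. The pair $(N,\Theta)$ defines a Fuchsian system on $\PP$, with singularities at $0$, at $\infty$ and at the conjugates of $\pi$. Relation \eqref{rel} says that the system near $\infty$ is the pullback under $u\mapsto u^p$ of the system near $0$. We use this to glue the two ends of an annulus, which is how the Fargues--Fontaine curve itself is built.

Several ingredients come from earlier work. We treat the filtration as in \cite{Ber,Kis}. Our formula for the Galois action is the one used by Breuil and Liu in the semistable case \cite{Liu}. The connection on a general $(\phi,\tau)$-module is due to Poyeton \cite{Poy}, and its relation with the Sen operator appears in the work of Gao \cite{Gao}. The proof of theorem \ref{C} uses an ultrametric version of Eliasson's method of almost reducibility \cite{Eli}. Finally, theorem \ref{B}(1) may be compared with the local model of Breuil, Hellmann and Schraen \cite{BHS}, which describes trianguline deformations at generic crystalline points.

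\subsection*{Organization of the paper}
In section 1 we attach equivariant bundles to logarithmic connections with a Frobenius structure. Section 2 uses locally analytic vectors to recover the connection from the bundle. Section 3 contains three lemmas on differential systems. Theorems \ref{A}, \ref{B} and \ref{C} are proved in sections 4, 5 and 6. The last section gives explicit formulas and proves theorem \ref{D}.

\section{Kummer extensions and logarithmic $\phi$-modules}

\subsection{Kummer extensions and rings of periods}
The field $E$ contains the conjugates of $K$, and we enlarge it freely. The letter $S$ denotes an affinoid $E$-algebra. To \emph{shrink} $S$ around a point is to pass to a small enough affinoid neighbourhood. We normalize $|p|=1/p$, and we write $|j|_\infty$ for the real absolute value. The cyclotomic character $\chi$ has weight $1$.

Let $P(u)\in F[u]$ be the minimal polynomial of $\pi$. Fix compatible systems $\tilde\pi$ and $\epsilon$ of $p^n$-th roots of $\pi$ and of primitive $p^n$-th roots of $1$. Let $K_\infty$ be the Kummer extension defined by $\tilde\pi$, and let $L$ be its Galois closure. We put $u=[\tilde\pi]$, $t=\log[\epsilon]$ and $\partial=u\frac{d}{du}$. We have $g(u)=[\epsilon]^{c(g)}u$, where $c(gh)=c(g)+\chi(g)c(h)$.

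Let $I\subset(0,+\infty)$ be a compact interval with rational endpoints. We let $\B^I$ be the ring of analytic functions over $F$ on the annulus $\{|u|=|\pi|^s,\ s\in I\}$. We let $\Bt^I$ be the completion of $W(\cO_{\Cp}^\flat)[1/p,1/u]$ for the norms $|\sum p^k[x_k]|_s=\max p^{-k}|x_k|^s$, $s\in I$. Our $s$ is $(p-1)/pr$ in the notation of \cite{KP}. We write $[s]$ for $[s,s]$, and a subscript $S$ denotes the completed tensor product with $S$ over $\Qp$. We use the following facts from \cite{FF}.

\begin{itemize}
\item The norm of $\Bt^I$ is the maximum of the norms at the two endpoints. The inclusion $\B^I\subset\Bt^I$ is isometric, and $\phi:\Bt^{pI}\to\Bt^I$ is bijective.
\item In $\Bt^I$, the element $t$ is a unit times the product of the $\phi^n(P(u))$ with $p^{-n}\in I$. If $1\in I$, the $P$-adic completions of $\B^I$ and $\Bt^I$ are $K[\![\xi]\!]$ and $\B_{\mathrm{dR}}^+$, where $\xi=\log(u/\pi)$.
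\item A bundle $\cE$ on the curve amounts to a finite free $\Bt^{[b,pb]}$-module with a $\phi$-semilinear isomorphism between its restrictions to $[pb]$ and $[b]$. It has a module of sections $\cE^I$ for each $I$.
\item The map $\phi-1:\Bt^{[b,pb]}\to\Bt^{[b]}$ is surjective, with kernel $\Qp$. The functor $V\mapsto V\otimes\cO$ identifies representations of $\G_K$ with equivariant bundles which are semistable of slope $0$.
\end{itemize}

Let $\varrho=p^{1/(3p-3)}$, so that $1<\varrho<p$. The $n$-th Teichm\"uller coordinate of $[\epsilon]-1$ is divisible by $\epsilon^{1/p^n}-1$. This gives
\begin{equation}\label{sizet}
|t|_s=|[\epsilon]-1|_s\le \varrho^{-1}p^{-1/(p-1)}\quad\text{for } s\ge 2/3 .
\end{equation}

\subsection{Logarithmic $\phi$-modules}
From now on $I=[b,pb]$, with $b$ rational and $2/3\le b<1$. Thus $t/P(u)$ is a unit of $\Bt^I$.

\begin{defi}
A \emph{logarithmic $\phi$-module} over $S$ is a finite free $\B^I_S$-module $M$ with:
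\begin{enumerate}
\item an operator $\theta:M\to P^{-1}M$ satisfying the Leibniz rule for $\partial$, whose spectral radius on the restrictions $M^{[b]}$ and $M^{[pb]}$ is $<\varrho$;
\item a semilinear map $\phi:M^{[pb]}\to M^{[b]}$, taking a basis to a basis, such that $\theta\phi=p\phi\theta$.
\end{enumerate}
The \emph{residue} of $M$ is the endomorphism $R$ of $M/PM$ induced by $\xi\theta$.
\end{defi}

The bound in (1) is preserved by tensor operations. It is also preserved by small perturbations, since it says that $\|\theta^k\|<\varrho^k$ for some $k$.

\begin{prop}\label{action}
The formula $g(m)=\sum_{j\ge0}\frac{(c(g)t)^j}{j!}\theta^j(m)$, for $m\in M$, defines a continuous semilinear action of $\G_K$ on $\Bt^I_S\otimes M$ which commutes with $\phi$. We thus obtain an equivariant bundle $\cE(M)$. If $S$ is finite over $E$, the Sen operator of $\cE(M)$ is conjugate to $R$.
\end{prop}
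\begin{proof}
Since $\theta^j(m)\in P^{-j}M$, each term lies in $\Bt_S^I\otimes M$. The series converges at both endpoints by \eqref{sizet}, hence on $I$. Semilinearity follows from the Leibniz rule, and the group law from the cocycle relation for $c$. The action commutes with $\phi$ because $\phi(t)=pt$.

Let $\omega\in\Cp^\times$ be the image of $t/\xi$. From $g(\xi)=\xi+c(g)t$ we get $1+c(g)\omega=\chi(g)\omega/g(\omega)$. Since $\xi^j\theta^j/j!=\binom{\xi\theta}{j}$, an element $g$ close to $1$ acts on $M/PM\subset\Cp\otimes_KM/PM$ by $(1+c(g)\omega)^R$. Choose $\omega_0\in\overline K$ close to $\omega$. Then an open subgroup acts on the vectors $(\omega/\omega_0)^Rm$ through $\chi(g)^R$.
\end{proof}

We call $M$ \emph{admissible} if $\cE(M)=V(M)\otimes\cO$ for a representation $V(M)$.

\begin{lemm}\label{perturb}
Let $M$ be an admissible logarithmic $\phi$-module over $E$.
\begin{enumerate}
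\item If $M$ is the fibre at $x$ of a module $M_S$, then after shrinking $S$ the bundle $\cE(M_S)$ comes from a family of representations over $S$.
\item If the matrices of $P\theta$ and $\phi$ on modules $M_n$ tend to those on $M$, then $M_n$ is admissible for $n\gg0$, and $V(M_n)\to V(M)$ in suitable bases.
\end{enumerate}
\end{lemm}
\begin{proof}
Use the change of basis which trivializes $\cE(M)$. In both cases, the new matrix $\Phi$ of $\phi$ is close to $1$. As $\phi-1$ has a continuous linear section, successive approximation gives a matrix $U$ over $I$ with $U^{-1}\Phi\phi(U)=1$ and $\|U-1\|=O(\|\Phi-1\|)$. In the resulting basis, the matrices of the elements of $\G_K$ are fixed by $\phi$, so they have entries in the coefficient ring. In case (2) they converge uniformly on $\G_K$, because the series of proposition \ref{action} converges uniformly in $n$ and $g$.
\end{proof}

\section{Locally analytic vectors}

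We call a vector \emph{Kummer-analytic} if it is fixed by $\G_{K_\infty}$ and locally analytic for $\Gal(L/K)$. Let $\nabla_\tau$ be the derivative of the action of $\Gal(L/K(\mu_{p^\infty}))$ with respect to the coordinate $c$. It equals $t\theta$ on a logarithmic $\phi$-module. Let $I_0=[1/p,p]$. The letter $q$ denotes a power of $p$.

\begin{theo}[Gao--Poyeton, Karnataki--Poyeton]\label{overconv}\leavevmode
\begin{enumerate}
\item The ring of Kummer-analytic vectors of $\Bt_S^{I_0}$ is $\bigcup_q\B_S^{I_0}[u^{1/q}]$.
\item Let $V$ be a family of representations over a reduced $S$. After shrinking $S$ around a given point, $\Bt_S^{I_0}\otimes_SV$ has a basis of Kummer-analytic vectors.
\end{enumerate}
\end{theo}
\begin{proof}
We may replace $I_0$ by $p^{-n}I_0$, using $\phi^n$. Then (1) is \cite[Thm.~3.4.4]{GP}, applied to the coordinates in an orthonormal basis of $S$. For (2), take the overconvergent family of $(\phi,\tau)$-modules of \cite[Thm.~A and \S5]{KP}. It consists of pro-analytic vectors, it is locally free, and a basis of one fibre over a closed annulus lifts to a basis over a neighbourhood.
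\end{proof}

\begin{lemm}\label{lavectors}
Let $M$ be a logarithmic $\phi$-module over $E$. The Kummer-analytic vectors of $\cE(M)^{I_0}$ span $\bigcup_qM[u^{1/q}]$ over $\bigcup_q\B^I_E[u^{1/q}]$.
\end{lemm}
\begin{proof}
Glue $M$ and its translates by $\phi^{\pm1}$. We get a module over $\B_E^{I_0}[u^{1/p}]$, which is free because this ring is a product of principal ideal domains. A basis of it is a Kummer-analytic basis of $\cE(M)^{I_0}$. The coordinates of a Kummer-analytic vector in such a basis are Kummer-analytic \cite[Prop.~2.3]{BC16}, and theorem \ref{overconv}(1) applies.
\end{proof}

We have $M[u^{1/q}]=\bigoplus_\alpha u^\alpha M$, where $\alpha\in\{0,1/q,\dots,(q-1)/q\}$. Let $\pr$ be the projection onto $M$, and let $\ell(T)=\prod_{\alpha\neq0}(1-T/\alpha)$.

\begin{lemm}\label{projector}
On the circles $[b]$ and $[pb]$, the operator $\ell(\theta)-\pr$ is topologically nilpotent. Hence $\pr=\lim_k\ell(\theta)^{p^k}$ preserves every closed $\theta$-stable subspace.
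\end{lemm}
\begin{proof}
On $u^\alpha M$, the operator $\theta$ is $\alpha+\theta_M$. Distinct $\alpha$'s are at distance at least $p$, and $\prod_{\alpha'\neq\alpha}|\alpha'-\alpha|$ does not depend on $\alpha$. Therefore, on the disc $|T|\le\varrho$, we have $|\ell(T)-1|\le\varrho/p$, and $|\ell(\alpha+T)|\le\varrho/p$ for $\alpha\ne0$.
\end{proof}

\begin{prop}\label{fullyfaithful}
The functor $M\mapsto\cE(M)$ is fully faithful on logarithmic $\phi$-modules over $E$. Every saturated equivariant $E$-subbundle $\cE'$ of $\cE(M)$ is $\cE(M')$ for a saturated subobject $M'$ of $M$.
\end{prop}
\begin{proof}
By lemma \ref{lavectors}, a morphism $\cE(M_1)\to\cE(M_2)$ sends $M_1$ into some $M_2[u^{1/q}]$. It commutes with $\theta=\nabla_\tau/t$, hence with $\pr$, so it sends $M_1$ into $M_2$.

Let $r$ be the rank of $\cE'$. After multiplying its Frobenius by a scalar, $\det\cE'$ has degree $0$ and comes from a character of $\G_K$. By theorem \ref{overconv}(2) and lemma \ref{lavectors}, it has a generator $x\in\bigwedge^rM[u^{1/q}]$. Then
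\[
M_q'=\{m\in M[u^{1/q}]:m\wedge x=0\}=M[u^{1/q}]\cap\cE'^{\,I}
\]
is saturated and spans $\cE'^{\,I}$. It is stable under $P\theta$, because $\cE'^{\,I}$ is closed and $\G_K$-stable. By lemma \ref{projector} it is stable under $\pr$, hence under each $u^\alpha\pr u^{-\alpha}$. Thus $M'_q=M'[u^{1/q}]$ with $M'=M\cap\cE'^{\,I}$, and $M'$ is a subobject of $M$.
\end{proof}

\section{Three lemmas on differential systems}

In this section $\partial=z\frac{d}{dz}$ for a coordinate $z$, and matrices have size $d$. A change of basis $g$ turns $\partial+A$ into $\partial+g*A$, where $g*A=g^{-1}Ag+g^{-1}\partial g$. The first lemma is a quantitative form of Clark's convergence theorem \cite{Cla}.

\begin{lemm}\label{fuchs}
Let $C$ and $B=\sum_{j\ge1}B_jz^j$ be matrices over $S$, with $C$ constant and $\|B_j\|\le\epsilon$. Assume that $j+\ad C$ has an inverse, of norm $\kappa_j$, for all $j\ge1$. Then there is a unique $Y=1+\sum_{j\geq 1}Y_jz^j$ with $Y*(C+B)=C$, and
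\begin{equation}\label{est1}
\|Y_j\|\le\epsilon\kappa_j\prod_{0<i<j}\max(1,\epsilon\kappa_i).
\end{equation}
Assume moreover that $\kappa_j\le\Lambda\prod_\mu|j+\mu|^{-1}$, for a list of $d^2$ elements $\mu$ of $\overline{\Z}_p$. If $\beta\le1$ is a power of $p$ with $\epsilon\Lambda\le\beta^{d^2}$, then
\begin{equation}\label{est2}
\|Y_j\|\le p^{d^2\beta j}\prod_\mu\max_{0<i\le j}|i+\mu|^{-1}.
\end{equation}
\end{lemm}
\begin{proof}
The recursion $(j+\ad C)Y_j=-\sum_{i<j}B_{j-i}Y_i$ gives \eqref{est1}. We have $\max(1,\epsilon\kappa_i)\le\prod_\mu\max(1,\beta/|i+\mu|)$. Fix $\mu$, and let $i_0$ minimize $|i+\mu|$ for $0<i\le j$. For $i\ne i_0$ we have $|i+\mu|\ge|i-i_0|$, and $\prod_{i\ne i_0}\max(1,\beta/|i-i_0|)\le p^{\beta j}$. This gives \eqref{est2}.
\end{proof}

If $C$ has entries in $E$ and integral eigenvalues, then by Cramer's rule we can take for $\mu$ the eigenvalues of $\ad C$, with $\Lambda=\max(1,\|C\|)^{d^2}$.

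\begin{lemm}\label{ift}
Consider matrices of functions on a closed annulus. Let $C$ be constant, and let $\Pi$ be a projector commuting with $\partial_C=\partial+\ad C$, on whose image $\partial_C$ is invertible. Let $\Lambda\ge1$ bound the norms of $\partial_C$ and $\partial_C^{-1}\Pi$. If $\|B\|<\Lambda^{-3}$, there exists $g$ such that $g*(C+B)=C+B'$, with $\Pi B'=0$, $\|g-1\|\le\Lambda\|B\|$ and $\|B'\|\le\Lambda^2\|B\|$.
\end{lemm}
\begin{proof}
For $g=1+X$ we have $B'=(1+X)^{-1}(\partial_CX+B+BX)$. Write this as $\partial_CX+B+Q(X)$. On the ball $\|X\|\le\Lambda\|B\|$, the map $Q$ is $\Lambda^2\|B\|$-Lipschitz and $Q(0)=0$. Take the fixed point of $X\mapsto-\partial_C^{-1}\Pi(B+Q(X))$.
\end{proof}

A small perturbation of a constant system need not be equivalent to a constant system, because of $p$-adic Liouville numbers. The next lemma says that it is almost so, with an error much smaller than the inverse of the size of the change of basis. Let $\|\cdot\|_w$ be the norm on the annulus $p^{-w}\le|z|\le p^w$.

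\begin{lemm}\label{kam}
Let $0<w\le1$, and let $C_0$ be a constant matrix with integral eigenvalues. Assume that $\|A-C_0\|_w$ is small enough. Then there are arbitrarily large real numbers $J$ for which one can find $g$, and a constant matrix $C$ with integral eigenvalues, such that
\[
\|g^{\pm1}\|_{w/2}\le p^{O(J^{1/8})},\qquad\|g*A-C\|_{w/2}\le p^{-J^{1/2}},\qquad\|C\|\le J^{O(1)},
\]
and $\|(j+\ad C)^{-1}\|\le J^{O(1)}$ for all integers $j$ with $0<|j|_\infty\le J/2$. If $A$ and $C_0$ are block diagonal, so are $g$ and $C$.
\end{lemm}
\begin{proof}
We describe one step of an iteration. The implied constants depend only on $d$. Suppose that $A=C+B$, where $C$ has integral eigenvalues, $\|C\|\le\beta^{-1}$ and $\|B\|_w\le\beta^{c_1}$. Here $\beta=p^{-m}$ is small, and $c_1$ is a large constant depending only on $d$.

Group the eigenvalues of $C$ into classes modulo $p^m$, with representatives $\lambda_a$. The corresponding spectral projectors $e_a$ have norm at most $\beta^{-O(1)}$. Call a term $z^je_aXe_{a'}$, or its index $j$, \emph{resonant} if $|j+\lambda_a-\lambda_{a'}|\le\beta$. On the non-resonant terms, $\partial_C$ has an inverse of norm at most $\beta^{-O(1)}$. By lemma \ref{ift}, after a change of basis close to $1$, we may assume that $B$ has only resonant terms, and that $\|B\|_w\le\beta^{c_1-O(1)}$.

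For each pair $(a,a')$, the resonant indices form at most one class modulo $p^m$. So at most $d^2$ of them satisfy $|j|_\infty\le p^m/4$. Among the numbers $(p^m/4)^{8^{-i}}$, for $0\le i\le d^2$, we can therefore choose $J$ such that no resonant index satisfies $J^{1/8}<|j|_\infty\le J$. Note that $\beta^{-1}\le J^{O(1)}$.

Write $a\sim a'$ if the pair has a resonant index $j_{aa'}$ with $|j_{aa'}|_\infty\le J^{1/8}$. By the choice of $J$, this is an equivalence relation, and $j_{aa'}+j_{a'a''}=j_{aa''}$. Hence $j_{aa'}=k_a-k_{a'}$, with $|k_a|_\infty\le J^{1/8}$. Make the change of basis $h=\sum z^{k_a}e_a$, for which $\|h^{\pm1}\|_w\le p^{O(J^{1/8})}$. It replaces $C$ by $C^\flat=C+\sum k_ae_a$, and it turns the terms of index $j_{aa'}$ into constants. Let $C^+$ be the sum of $C^\flat$ and these constants. The other terms of $B$ have $|j|_\infty>J$, so with $w^+=w-J^{-1/4}$ we get
\[
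\|h*A-C^+\|_{w^+}\le p^{-J^{3/4}+O(J^{1/8})}\le p^{-J^{1/2}}.
\]
If $0<|j|_\infty\le J/2$, the index $j+k_a-k_{a'}$ is not resonant for $(a,a')$. Thus $\|(j+\ad C^\flat)^{-1}\|\le\beta^{-O(1)}$. Since $\|C^+-C^\flat\|\le\beta^{c_1-O(1)}$, the same bound holds for $C^+$ if $c_1$ is large, and $C^+$ has integral eigenvalues.

We repeat the step with the smallest power $\beta^+$ of $p$ such that $(\beta^+)^{c_1}\ge p^{-J^{1/2}}$. This is allowed because $\|C^+\|\le J^{O(1)}\le1/\beta^+$. The next value of $J$ is exponentially large in $J^{1/2}$. So, if the first $\beta$ is small, the total loss of width is less than $w/2$. The product of the changes of basis up to a given step has the required size.
\end{proof}

\section{Filtered $(\phi,N,\Theta)$-modules and representations}

\subsection{The construction}
Let $D$ be a filtered $(\phi,N,\Theta)$-module, free of rank $d$ over $F\otimes E$. Over $S$, we also ask that the graded pieces of the filtration be projective. A subobject is a submodule stable under $\phi$, $N$ and $\Theta$, with the induced filtration. Weak admissibility means, as usual, that $t_H(D)=t_N(D)$ and $t_H(D')\le t_N(D')$ for all subobjects $D'$.

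On the trivial bundle $D\otimes_F\cO_{\PP}$, consider the Fuchsian connection
\begin{equation}\label{system}
\theta=\partial+N+\Tr_{K/F}\Big(\frac{u}{u-\pi}\,\Theta\Big).
\end{equation}
It amounts to one system of rank $d$ for each embedding of $F$ in $E$. Its matrix takes the value $N$ at $0$. By \eqref{rel}, it takes the value $N_\infty=p\phi N\phi^{-1}$ at $\infty$.

We call $\mu\in\overline{\Z}_p$ \emph{Diophantine} if it is not a nonzero integer and $|\mu\pm j|^{1/j}\to1$ as $j\to+\infty$. This holds for $0$, for all $\mu\notin\Zp$, and for almost all $\mu\in\Zp$. It passes from $\mu$ to $p\mu$. We let $\ad N$ and $\ad\Theta$ act on $\End_{F\otimes E}(D)$ and $\End_{K\otimes E}(D_K)$.

\begin{defi}\label{convergent}
Assume that $N$ has integral eigenvalues, that $\ad N$ has Diophantine eigenvalues, and that no eigenvalue of $\ad\Theta$ is a nonzero integer. Then there are unique formal series $Y_0$, $Y_\infty$ and $Y_\pi$, in $u$, $1/u$ and $\xi$ respectively, with constant term $1$, such that
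\[
\theta Y_0=Y_0(\partial+N),\qquad\theta Y_\infty=Y_\infty(\partial+N_\infty),\qquad\theta Y_\pi=Y_\pi(\partial+\Theta/\xi).
\]
We say that $D$ is \emph{convergent} if moreover $Y_0$ and $Y_\infty$ converge on discs strictly larger than $\{|u|\le|\pi|^{2p/3}\}$ and $\{|u|\ge|\pi|^{2/3}\}$ respectively.
\end{defi}

By \eqref{est2}, the last condition is automatic if the matrices of $N$ and $\Theta$ have norm at most $(3p[K:F]d^2)^{-d^2}$. It is also automatic if $\Theta=0$, since then $Y_0=Y_\infty=1$.

Let $D$ be convergent, and let $b$ be close enough to $2/3$. The matrices $Y_0$ and $Y_\infty$ are invertible on their discs, because their determinants satisfy nonsingular equations of order $1$. We put
\[
M(D)=\Big\{m\in D\otimes_F\B^I[1/P]\ :\ Y_\pi^{-1}m\in\sum_i\xi^{-i}\Fil^iD_K[\![\xi]\!]\Big\},
\qquad\phi_M=Y_\infty\circ\phi\circ Y_0^{-1}.
\]
We have $\theta\phi_M=p\phi_M\theta$, because $N_\infty\phi=p\phi N$. The poles of $\theta$ are logarithmic, because $\Theta$ preserves the filtration. On the two circles, $\theta$ is conjugate to $\partial+N$ or $\partial+N_\infty$, so it has spectral radius at most $1$. Thus $M(D)$ is a logarithmic $\phi$-module.

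We put $\cE(D)=\cE(M(D))$, which does not depend on $b$. By uniqueness, the three series are compatible with subobjects, quotients and Tate twists, so $\cE$ is an exact functor which commutes with twists. The residue of $M(D)$ acts as $\Theta-i$ on $\mathrm{gr}^iD_K$. Theorem \ref{A}(1) therefore follows from proposition \ref{action}.

If $\Theta=0$, the map $m\mapsto\exp(N\log u)m$ identifies $\Bt^I\otimes_F D$ with $(\Bt^I[\log u]\otimes_F D)^{N=0}$, where $N(\log u)=-1$. It commutes with $\phi$ and $\G_K$. It respects the lattices over $\B^+_{\mathrm{dR}}$ for the branch $\log\pi=0$, since $Y_\pi=\exp(-\xi N)$. So $\cE(D)$ is the bundle of \cite[Ch.~10]{FF}, whose space of sections is $V_{\mathrm{st}}(D)$.

\subsection{Morphisms and extensions}

\begin{prop}\label{hom}
If $D_1\oplus D_2$ is convergent, then $\Hom(D_1,D_2)=\Hom(\cE(D_1),\cE(D_2))$, and every extension of $D_1$ by $D_2$ is convergent.
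\end{prop}
\begin{proof}
We also write $N$ and $\Theta$ for the induced operators on linear maps from $D_1$ to $D_2$. By proposition \ref{fullyfaithful}, it suffices to consider a morphism $f:M(D_1)\to M(D_2)$. On the circle $[pb]$, write $Y_0^{-1}fY_0=\sum f_ju^j$. Then $(j+N)f_j=0$, so $f_j=0$ for $j\neq0$. Hence $f$ extends to the disc around $0$. In the same way, it extends to the disc around $\infty$ and has no pole along $P=0$. So $f$ is constant. It then commutes with $N$ and $\Theta$, and with the three series. Therefore it commutes with $\phi$ and respects the filtrations.

For an extension, $Y_0$ is the product of the series for $D_2\oplus D_1$ and a matrix $\left(\begin{smallmatrix}1&Z\\0&1\end{smallmatrix}\right)$, where $(\partial+N)Z$ converges on a disc as in definition \ref{convergent}. By the Diophantine condition, $Z$ has the same radius of convergence. The same argument applies at $\infty$.
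\end{proof}

\begin{proof}[Proof of theorem \ref{A}(2)]
By proposition \ref{hom}, the map on $\Ext^1$ is defined and injective. We compare dimensions. Let $H=\Hom_{F\otimes E}(D_1,D_2)$, and write $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. An extension is obtained from $D_2\oplus D_1$ by three operations. We replace $\phi$ by $n(x)\phi$. We add upper right entries $y$ to $N$ and $w$ to $\Theta$. Finally, we transport $\Theta$ and the filtration by $n(z)$. Here
\[
(x,y,z,w)\in H\oplus H\oplus H_K\oplus\Fil^0H_K,
\]
and \eqref{rel} says that this element is in the kernel of the map to $H$ given by
\[
\delta(x,y,z,w)=(p\phi-1)y-N_\infty x-\Tr_{K/F}(w-\Theta z).
\]
Changes of splittings act by translation, through a linear map on $H\oplus\Fil^0H_K$ whose kernel is $\Hom(D_1,D_2)$.

The dual of the cokernel of $\delta$ consists of the $v\in H^*$ with $\phi v=pv$, $N_\infty v=0$, $\Theta v=0$ and $v\in\Fil^1H_K^*$. Since $N=N_\infty-\Tr_{K/F}\Theta$, this space is $\Hom(D_2,D_1(1))$. If $d_i$ is the rank of $D_i$, we find
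\[
\dim\Ext^1(D_1,D_2)=[K:\Qp]\,d_1d_2+\dim\Hom(D_1,D_2)+\dim\Hom(D_2,D_1(1)).
\]
By proposition \ref{hom}, Tate duality and the Euler characteristic formula, this is the dimension of $\Ext^1_{\G_K}(V(D_1),V(D_2))$.
\end{proof}

\subsection{Weak admissibility}

\begin{proof}[Proof of theorem \ref{A}(3)]
By proposition \ref{fullyfaithful}, we must describe the saturated subobjects $M'$ of $M(D)$. Fix an embedding of $F$, and identify $\theta$ with $\partial+N$ on the circle $[pb]$. This connection is a successive extension of the irreducible connections $\partial+\lambda$, where $\lambda$ is an eigenvalue of $N$. So a nonzero subconnection contains a vector $m\neq0$ with $\theta m=\lambda m$ for such a $\lambda$. No two eigenvalues differ by a nonzero integer, so $m$ is constant. By induction on the rank, $M'$ is constant on the circle, and it extends over the disc around $0$. The same holds at $\infty$.

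Thus $M'[1/P]$ comes from a $\theta$-stable subbundle $\cV'$ of $D\otimes\cO_{\PP}$. Its degree is minus the sum of the traces of its residues. This integer lies in the group generated by the eigenvalues of $N$ and $\Theta$, so it is $0$. A subbundle of degree $0$ of a trivial bundle is constant. Hence $\cV'=D'\otimes\cO$, where $D'$ is stable under $N$ and $\Theta$. The three series preserve $D'$, so $D'$ is stable under $\phi$ and $M'=M(D')$.

It remains to compute degrees. The functions $\det Y_0$ and $\det Y_\infty$ are units on closed discs, with value $1$ at the centre. So $a=\det Y_\infty/\phi(\det Y_0)$ satisfies $\|a-1\|<1$, and it has $n$-th roots for all $n$ prime to $p$. The line bundle glued by $a$ therefore has degree $0$. It follows that $\cE(D')$ has the same degree as the bundle of the underlying filtered $\phi$-module, namely $t_H(D')-t_N(D')$. The Harder--Narasimhan filtration of $\cE(D)$ is stable under $\G_K$ and $E$. So $\cE(D)$ is semistable of slope $0$ if and only if $D$ is weakly admissible.
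\end{proof}

\section{Families of representations}

We recall that the completed local rings of $\cX$ classify framed deformations over Artinian $E$-algebras. By the work of B\"ockle, Iyengar and Pa\v{s}k\={u}nas \cite{BIP1,BIP2}, the space $\cX$ is normal, and each of its components contains a crystalline point with regular Hodge--Tate weights.

\subsection{Deformations}

\begin{lemm}\label{family}
Let $D_S$ be a filtered $(\phi,N,\Theta)$-module over $S$ whose fibre $D$ at $x$ is convergent. Assume that $D$ is generic, or that $N$ is constant. After shrinking $S$, the construction of section 4 gives a logarithmic $\phi$-module $M(D_S)$ over $S$.
\end{lemm}
\begin{proof}
After the change of basis $Y_0(D)$, the matrix of $\theta$ on the disc around $0$ is $N_S+B$, where $B(0)=0$. Shrinking $S$ makes $B$ as small as we wish. If $N$ is constant, we apply \eqref{est2} directly. If $D$ is generic, then $\det(j+\ad N_S)=j^dQ(j)$, where the fibre of $Q\in S[T]$ at $x$ has no root in $\Zp$. After shrinking, the $Q(j)^{-1}$ are bounded, and \eqref{est2} applies with all $\mu$ equal to $0$. The same argument works at $\infty$. Only finitely many coefficients of $Y_\pi$ enter the definition of $M(D_S)$, and they are defined near $x$.
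\end{proof}

\begin{proof}[Proof of theorem \ref{B}]
Let $A$ be a local Artinian $E$-algebra. A deformation of $D$ over $A$ is an iterated extension of copies of $D$. It is therefore convergent and admissible, and it gives a deformation of $V(D)$. Conversely, let $V_A$ be a deformation of $V(D)$. By theorem \ref{A}(2) and induction, $V_A=V(D_A)$ for an iterated extension $D_A$, on which $A$ acts.

Choose a composition series of ideals $\mathfrak a_k=\mathfrak a_{k+1}+Ea_k$ of $A$. Multiplication by $a_k$ induces an isomorphism from $V(D)$ to $\mathfrak a_kV_A/\mathfrak a_{k+1}V_A$. It therefore induces an isomorphism of filtered modules from $D$ to the corresponding subquotient of $D_A$. So $D_A$ and the graded pieces of its filtration are free over $A$, and $D_A$ is a deformation of $D$. Together with full faithfulness, this proves (1).

Genericity is an open condition. Lemmas \ref{family} and \ref{perturb} give the family $(r_z)$ in (2). The map to $\cX$ is formally smooth at $(D,1)$ by (1). Hence it is smooth near this point, and its image contains a neighbourhood of $V(D)$.
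\end{proof}

\subsection{Neighbouring representations}
We now descend the family of $(\phi,\tau)$-modules of \cite{KP} to our fixed annulus.

\begin{prop}\label{neighbours}
Let $D$ be convergent and admissible, and let $x\in\cX$ correspond to $V(D)$. Choose $b$ such that $M=M(D)$ is defined. On a neighbourhood $\operatorname{Sp}S$ of $x$, the universal representation $V_S$ comes from a logarithmic $\phi$-module over $S$ with fibre $M$ at $x$.
\end{prop}
\begin{proof}
Since $\cX$ is normal, we can always shrink $S$ to a domain. Let $\m$ be the ideal of $x$, so that $\bigcap\m^k=0$. We use the following consequence.

$(*)$ Let $B'$ be a closed subspace of a Banach space $B$. An element of $S\widehat\otimes B$ which lies in $S/\m^k\otimes B'$ modulo every $\m^k$ belongs to $S\widehat\otimes B'$.

Take a basis $v$ as in theorem \ref{overconv}(2), and let $G$ be the matrix of $\nabla_\tau$ in it. Then $G$ is locally analytic, and $g(G)=\chi(g)G$ for $g\in\G_{K_\infty}$. The unit $t/(\phi^{-1}(P)P\phi(P))$ of $\Bt^{I_0}$ has the same two properties, so the quotient is Kummer-analytic. By theorem \ref{overconv}(1), for large $q$ the operator $\theta=\nabla_\tau/t$ maps $\cM=\B_S^I[u^{1/q}]\cdot v$ to $P^{-1}\cM$. By lemma \ref{lavectors}, we may increase $q$ so that $\cM/\m=M[u^{1/q}]$. Let $m_1,\dots,m_d\in\cM$ lift a basis of $M$.

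By theorem \ref{B}(1), $V_S/\m^k$ comes from a logarithmic $\phi$-module $M_k$ over $S/\m^k$. By lemma \ref{lavectors}, $M_k[u^{1/q'}]=(\cM/\m^k)[u^{1/q'}]$ for some $q'$. By lemma \ref{projector}, the projection onto $M_k$ preserves $\cM/\m^k$. The projections of the $m_i$ are then a basis of both modules, by Nakayama's lemma. Hence $\cM/\m^k=M_k[u^{1/q}]$ for all $k$, with the same $q$.

On the circles $[b]$ and $[pb]$, the operator $\ell(\theta)^2-\ell(\theta)$ is topologically nilpotent on $\cM/\m$. After shrinking $S$, it is so on $\cM$. Thus $e_i=\lim_n\ell(\theta)^{p^n}m_i$ exists on both circles, and the $e_i$ reduce modulo $\m^k$ to a basis of $M_k$. By $(*)$, they belong to $\cM$, and after shrinking they form a basis of it.

By $(*)$ again, the matrix of $P\theta$ in this basis has entries in $\B_S^I$, and that of $\phi$ lies in $\GL_d(\B_S^{[b]})$. After shrinking, the span of the $e_i$ satisfies the bound on the spectral radius. Finally, $g(e_i)$ is given by the series of proposition \ref{action}, since this holds modulo every $\m^k$.
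\end{proof}

\section{A density theorem}

\begin{lemm}\label{weights}
The points of $\cX$ whose Sen weights, for each embedding of $K$, are pairwise distinct modulo $\Zp$ are dense.
\end{lemm}
\begin{proof}
Let $\Delta(T)=\prod_\sigma\prod_{i\ne j}(T-w_{\sigma,i}+w_{\sigma,j})\in\cO(\cX)[T]$, where the $w_{\sigma,i}$ are the Sen weights. On a given component, choose a crystalline point with regular weights. By lemma \ref{perturb}, we can move its Frobenius slightly so that $p\phi-1$ is bijective on $\End(D)$. Then every $\Theta_1$ preserving the filtration gives a deformation over $E[\epsilon]/\epsilon^2$, with $\Theta=\epsilon\Theta_1$ and $N=\epsilon(p\phi-1)^{-1}\Tr_{K/F}\Theta_1$. By proposition \ref{action}, the weights have independent differentials at this point. So for each $a\in\Zp$, the function $\Delta(a)$ is nonzero on every component.

Take a small connected affinoid open of $\cX$, with a finite surjection onto a polydisc. Let $\Delta'(T)$ be the norm of $\Delta(T)$. By compactness of $\Zp$, the nonzero functions $\Delta'(a)$, scaled to have norm $1$, have only finitely many reductions up to scalars. Any point lying above a residue class where none of them vanishes has the required property.
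\end{proof}

\begin{proof}[Proof of theorem \ref{C}]
Apply proposition \ref{neighbours} with some $b>2/3$. On a fixed annulus around the circle $[2p/3]$, make the change of basis which turns the connection of $M(D)$ into $\partial+N$. After shrinking $S$, the connection of every fibre is so close to $\partial+N$ that lemma \ref{kam} applies, with one block for each embedding of $F$.

Let $M$ now denote a fibre whose Sen weights are as in lemma \ref{weights}. It suffices to show that $V(M)$ is a limit of points of $\cX^{\mathrm{gen}}$. We extend $M$ by Frobenius pullback to a closed annulus $W$, given by $b_1\le s\le pb_2$, where $b_1<2/3<b_2$ are close to $2/3$. We fix a basis of $M$ on $W$. Let $T_0$ and $T_\infty$ be the annuli given by $s\in[pb_1,pb_2]$ and $s\in[b_1,b_2]$.

Let $J$ tend to infinity as in lemma \ref{kam}. We call a quantity \emph{moderate} if its norm is at most $p^{O(J^{1/8})}$, and \emph{negligible} if its norm is at most $p^{-J^{1/4}+O(J^{1/8})}$. The constants may depend on $M$ but not on $J$.

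\emph{Step 1: choice of exponents.} Lemma \ref{kam} gives a constant matrix $C$ and a basis $g_0$ of $M$ on $T_0$. Put $\delta=p^{-\lfloor J^{1/4}\rfloor}$. Triangularize the blocks of $C$ over the ring of integers and change the diagonal entries. In this way we find $C'$ with $\|C'-C\|\le\delta$, whose eigenvalues are integral and have differences at distance at least $\delta$ from $\Zp$. Let $g_\infty=\phi(g_0)$, which is a basis on $T_\infty$, and let $C'_\infty=p\phi(C')$. The two bases and their inverses are bounded by a moderate number $H$. The matrices of $\theta$ in them differ negligibly from $C'$ and $C'_\infty$.

In steps 2 to 4, we treat each embedding of $F$ separately. Choose a root $\pi_1\in E$ of $P$, and put $\zeta=u-\pi_1$. The eigenvalues $w_i$ of the residue at $\pi_1$ are distinct modulo $\Zp$. By lemma \ref{fuchs}, on a small disc around $\pi_1$ the connection takes the form $\zeta\frac{d}{d\zeta}+\mathrm{diag}(w_i)$. Fix a closed annulus $T$ of positive width around $\pi_1$ inside this disc. Let $W^\circ$ be $W$ minus the hole of $T$.

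\emph{Step 2: extension over $0$ and $\infty$.} For an endomorphism $\alpha$ of $M$ on $W^\circ$, let $L_0(\alpha)$ be the part of degree $\le0$ in $u$ of its matrix in the basis $g_0$. Let $L_\infty(\alpha)$ be the part of degree $\ge0$ of its matrix in $g_\infty$. We claim that $L=(L_0,L_\infty)$ has a moderate right inverse.

Let $\eta$ be a matrix of norm $1$ on $T_0$ with only terms of degree $\le0$. The norm of such a matrix is attained on the inner boundary circle of $T_0$. Expand $g_0\eta g_0^{-1}$ in powers of $u$, and let $\eta_m$ be its part of degree $\le m$. There are constants $c,c'>0$ such that $\eta_m$ has norm at most $H^2p^{c'm}$ on $W$, while the remainder has norm at most $H^2p^{-cm}$ on the inner circle. With $z=u/\pi_1$, put
\[
\psi_n=(1-z)^{-2n}\sum_{j<n}\binom{2n}{j}(-z)^j .
\]
We have $|1-\psi_n|\le|z|^n$ for $|z|<1$, and $|\psi_n|\le|z|^{-n}$ for $|z|>1$. On $W^\circ$ we have $\|\psi_n\|\le p^{O(n)}$. After decreasing $c$, we get
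\[
\|L(\psi_n\eta_m)-(\eta,0)\|\le H^4\max(p^{-cm},p^{c'm-cn}).
\]
This is at most $1/2$ for suitable $m,n=O(J^{1/8})$, and $\psi_n\eta_m$ is then moderate. The symmetric construction works at $\infty$, with $1-\psi_n$. A geometric series now gives the claim.

Hence there is a negligible $\alpha$ such that $\theta+\alpha$ has matrices $C'+B_0$ and $C'_\infty+B_\infty$ in the two bases. Here $B_0$ and $B_\infty$ are negligible power series in $u$ and $1/u$ respectively, without constant term.

\emph{Step 3: restoring the pole at $\pi_1$.} On $T$, the connection $\theta+\alpha$ is a negligible perturbation of $\zeta\frac{d}{d\zeta}+\mathrm{diag}(w_i)$. We remove the off-diagonal entries by lemma \ref{ift}, with a constant $\Lambda$ independent of $J$. On a circle in the interior of $T$, we then remove the nonconstant part $\sum_{j\neq0}f_j\zeta^j$ of each diagonal entry, using $\exp(-\sum f_j\zeta^j/j)$. We obtain an automorphism $h$ on this circle, with $h-1$ negligible, such that $h^{-1}(\theta+\alpha)h$ extends inside the circle as a logarithmic connection $\theta_1$ negligibly close to $\theta$.

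By Cartan's lemma, $h=h_-h_+$, where $h_-$ is analytic outside the circle, $h_+$ is analytic inside, and both are negligibly close to $1$. Then
\[
\theta'=h_-^{-1}(\theta+\alpha)h_-=h_+\theta_1h_+^{-1}
\]
is a logarithmic connection on $M$ over $W$, and $P(\theta'-\theta)$ is negligible. The eigenvalues of each of its residues are still distinct modulo $\Zp$. In the bases $h_-^{-1}g_0$ and $h_-^{-1}g_\infty$, its matrices are $C'+B_0$ and $C'_\infty+B_\infty$.

\emph{Step 4: exact reduction.} Apply lemma \ref{fuchs} to $C'+B_0$, on the disc $s\geq pb_1$ rescaled to radius $1$. For $j\le J/2$ we have $\kappa_j\le J^{O(1)}$, so the $j$-th coefficient of $Y$ is negligible by \eqref{est1}. For $j>J/2$, \eqref{est2} bounds this coefficient by $p^{d^2\beta j}(pj/\delta)^{d^2}$, where $\beta\to0$ as $J\to\infty$. So $Y-1$ is negligible on any fixed smaller disc. The same estimates hold for $C'_\infty+B_\infty$. We obtain bases $g_0'$ and $g_\infty'$, negligibly close to $g_0$ and $g_\infty$, in which $\theta'$ has matrices exactly $C'$ and $C'_\infty$.

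\emph{Step 5: Frobenius.} Define $\phi'$ by $\phi'(g_0')=g'_\infty$. Then $\theta'\phi'=p\phi'\theta'$, and $\phi'-\phi$ is negligible. So $M'=(M,\theta',\phi')$ is a logarithmic $\phi$-module on $[2/3,2p/3]$. By lemma \ref{perturb}, it is admissible for large $J$, and $V(M')\to V(M)$.

\emph{Step 6: $M'$ comes from linear algebra.} The bases $g'_0$ and $g'_\infty$ extend $M'$ to a bundle $\cV$ with logarithmic connection on $\PP$. We trivialize it by a classical argument going back to Plemelj, again for each embedding of $F$. Let $v_1,\dots,v_d$ be a basis near $\pi_1$ in which the connection is constant and diagonal. For $k\in\Z^d$, let $\cV_k$ be the modification of $\cV$ with local basis $(\zeta^{k_i}v_i)$. Choose $\cV_k$ of maximal degree subject to $H^0(\cV_k)=0$, and let $\cV'=\cV_{k-(1,\dots,1)}$. By maximality, $\cV'$ has for each $i$ a section with value $\zeta^{k_i-1}v_i$ at $\pi_1$. Writing $\cV'=\bigoplus\cO(n_i)$, we deduce that $n_i\ge0$. On the other hand, $H^0(\cV_k)=0$ gives $n_i\le0$.

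So $\cV'=D'\otimes\cO$, and its connection has the form \eqref{system}. Define $\phi$ on $D'$ by sending the value of $g_0'$ at $0$ to the value of $g'_\infty$ at $\infty$. Then \eqref{rel} holds. Filter $D'_K$ by sums of eigenlines of $\Theta$, with the jumps which undo the modification. The module $D'$ is generic, it is convergent by step 4, and $M(D')=M'$.

This proves the density. Openness is theorem \ref{B}(2), and every component of $\cX$ contains a crystalline point.
\end{proof}

\section{Explicit computations}

In this section $K=\Qp$ and $\pi=p$, except in the first half of the proof of theorem \ref{D}. Another choice of $\pi$ only rescales the variable.

\subsection{Hypergeometric formulas}
For matrices $A$ and $B$, put
\[
\mathcal F(A,B;z)=\sum_{j\ge0}z^j\,(j+B)^{-1}(j-1+A)\cdots(2+B)^{-1}(1+A)\,(1+B)^{-1}A .
\]
With $z=u/p$, the equation for $Y_0=\sum Y_jz^j$ reads $(j+\ad N)Y_j=(j-1+N_\infty)Y_{j-1}-Y_{j-1}N$. There is a similar recursion at $\infty$. Hence, if $Nv=av$, the Frobenius of $M(D)$ is given by
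\[
\phi_M\big(\mathcal F(N_\infty-a,\,N-a;\,u/p)\,v\big)=\mathcal F(pa-N,\,pa-N_\infty;\,p/u)\,\phi(v).
\]
The action of $\tau$ is $\exp(t\theta)$, with $\theta=\partial+N+\frac{u}{u-p}(N_\infty-N)$.

In rank $1$, take $\phi=\lambda$, $N=a$ and the trivial filtration, and put $w=(p-1)a$. We have $\mathcal F(w,0;z)=(1-z)^{-w}$. In the basis $\prod_{n\ge1}(1-u^{p^n}/p)^w\,v$, the Frobenius is $\lambda(1-p/u)^{-w}$. This agrees with the formula of \cite[Thm.~C]{KP} for unramified twists of $\langle\chi\rangle^w$.

In rank $d$, take $\phi\in\GL_d(\cO_E)$, the trivial filtration, and a small $N$ which satisfies the conditions on eigenvalues of definition \ref{convergent} and theorem \ref{A}(3). All slopes of $\phi$ are $0$, so $D$ is weakly admissible, hence admissible. If $\phi$ and $N$ have no common proper invariant subspace, then $\cE(D)$ is irreducible. For $d\geq2$, the formulas above thus describe representations which are neither trianguline nor Hodge--Tate.

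\subsection{Limits of crystalline representations}

\begin{proof}[Proof of theorem \ref{D}]
Suppose that semistable representations $V_n$ tend to $V(D)$. The Sen weights of $V(D)$ are then in $\Zp$, and so are the eigenvalues of $\Theta$. By proposition \ref{neighbours}, $V_n=V(M_n)$ with $M_n\to M(D)$. By proposition \ref{fullyfaithful}, $M_n\simeq M(D_{\mathrm{st}}(V_n))$. So the connection of $M_n$ on the circle $[pb]$ is unipotent, and it tends to $\partial+N$.

Write $D=D'\oplus D''$, where $N$ has eigenvalues in $\Zp$ on $D'$ and outside $\Zp$ on $D''$. Apply lemma \ref{ift} to the off-diagonal blocks. For large $n$, the connection of $M_n$ has a direct summand close to $\partial+N|_{D''}$, on which $\theta$ is invertible. A nonzero summand of a unipotent connection has a nonzero horizontal section. Hence $D''=0$.

For the converse, let $a_1,a_2$ and $w_1,w_2$ be the eigenvalues of $N$ and $\Theta$. Keep $N$ fixed and move $\phi$, letting the filtration follow the eigenlines of $\Theta$. By lemmas \ref{family} and \ref{perturb}, the representation varies continuously. The trace of $\Theta$ is constant and its determinant is not, so $w_1$ is a nonconstant analytic function of $\phi$, hence an open map. As the positive integers are dense in $\Zp$, we may assume that $w_1=(p-1)a_1+j$ with $j\ge1$ an integer. Then $w_1-w_2$ is irrational.

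Let $z=u/p$. Consider the polynomials $v=\sum_{i=0}^jv_iz^i\in D[z]$ such that
\[
Nv_0=a_1v_0,\qquad\Theta v(1)=w_1v(1),\qquad N_\infty v_j=pa_1v_j .
\]
They form a space of dimension at least $2j-1$. The operator $\theta-a_1-\frac{z}{z-1}w_1$ maps it to the space of polynomials of degree $<j$ vanishing at $0$, which has dimension $2j-2$. So it kills some $v\ne0$. Since $a_1-a_2$ is irrational, $v_0$ and $v_j$ are nonzero. The line spanned by $v$ is therefore spanned by $Y_0v_0$ near $0$, and by $Y_\infty\phi(v_0)$ near $\infty$. It is thus stable under $\phi_M$. We obtain an exact sequence
\[
0\to M(D_1)\to M(D)\to M(D_2)\to0,
\]
where $D_i$ has rank $1$ and $N=a_i$. So $V(D)$ is trianguline, with parameters $(\delta_1,\delta_2)$, say.

Replace the $a_i$ in $D_i$ by integers $a_{i,n}$ which tend to $a_i$ in $\Zp$, and such that $a_{1,n}-a_{2,n}\to+\infty$ in $\mathbf R$. For an integer $a$, multiplying the basis by $u^{-a}(u-p)^{-(p-1)a}$ reduces a rank $1$ module to the case $N=\Theta=0$. So we obtain crystalline characters $\delta_{i,n}$. They tend to $\delta_i$ by lemma \ref{perturb}, applied after scaling Frobenius to reach degree $0$.

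The weight of $\delta_1\delta_2^{-1}$ is not an integer. So near $(\delta_1,\delta_2)$, the extensions of the corresponding rank $1$ $(\phi,\Gamma)$-modules form a line bundle over the space of pairs of characters \cite{Col,KPX}. Our extension thus spreads to a family of $(\phi,\Gamma)$-modules. A family which is \'etale at a point comes from representations near that point \cite[Thm.~0.2]{KL}. The weight of $\delta_{1,n}\delta_{2,n}^{-1}$ tends to $+\infty$ while its slope stays bounded, so for large $n$ we have $H^1=H^1_f$ for this character. The fibres at $(\delta_{1,n},\delta_{2,n})$ are therefore crystalline, and they tend to $V(D)$.
\end{proof}

For example, let $N$ be a small diagonal matrix over $\Zp$, and let $\phi\in\GL_2(\Zp)$ be close enough to $1$. By Hensel's lemma, $\Theta$ has its eigenvalues in $\Zp$. For almost all such pairs, $V(D)$ is a limit of crystalline representations which is neither trianguline nor Hodge--Tate.

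\end{document}
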